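\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\KK}{\mathsf K}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\Ga}{\Gamma}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}
\newcommand{\lz}{(\!(z)\!)}
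\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}

\title{On the fusion rules of the orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a cancellation-free rule for the fusion coefficients of the affine
Lie algebras of types $B$ and $D$. It holds in every rank, at every level
$\ell\geq3$, and for all weights, tensor or spinor. A fusion coefficient is
expressed as the number of leaves with a given label in a finite forest,
which is generated by explicit moves of rank one. The proof compares a
product of two flag varieties with orbits of a symmetric subgroup in an
affine flag variety, and studies the twisted canonical sheaves of these orbits.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper gives a rule without signs for the fusion coefficients of the
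orthogonal groups. The rule takes some preparation to state, and it appears
in \S\ref{rule}. Here we recall the problem, describe the form of the answer
and sketch the proof.

Let $\mathfrak g$ be a simple Lie algebra and $\ell$ a positive integer. The
fusion coefficient $N_{\la\mu}^\nu$ is the dimension of the space of
conformal blocks of level $\ell$ on the projective line with three marked
points. There are two general formulas for it. The Verlinde formula is a
trigonometric sum, and the Kac--Walton formula (\cite[Exercise 13.35]{Kac},
\cite{Wa}) is an alternating sum over the affine Weyl group. Neither shows
that the answer is nonnegative. For $\ell\gg0$ one recovers the tensor product
multiplicities, which are counted by the paths of Littelmann \cite{Li}. A rule
of this nature for finite $\ell$ has been sought since the early 1990s; see
\cite{BCM} and \cite[\S4.9]{Wa2}.

The problem is solved in type $A$. There is a closed formula for
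$\mathfrak{sl}_3$ \cite{BMW}. For $\mathfrak{sl}_n$, the fusion coefficients
are Gromov--Witten invariants of Grassmannians \cite{Wi}, hence intersection
numbers on two-step flag varieties \cite{BKT}, and these count puzzles
\cite{BKPT}. For the orthogonal algebras, the levels $1$ and $2$ are known
explicitly (see \cite{NR} for level $2$), and
$\mathfrak{so}_5\cong\mathfrak{sp}_4$ is treated in \cite{BCM}, assuming the
existence of a fusion basis. We know of no rule in the literature that covers
all levels for any $\mathfrak{so}_m$ with $m\geq7$. We prove the following.

\medskip
\noindent\textbf{Main result.} \emph{Let $m\geq3$ and $\ell\geq3$. Every fusion
coefficient of $\mathfrak{so}_m$ at level $\ell$ is the number of leaves with
prescribed labels in an explicitly constructed finite forest.}
\medskip

A vertex of the forest consists of a monomial matrix and two rational vectors.
Its children are found by applying simple reflections according to a table
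with no negative entries. The construction is recursive and involves
auxiliary choices, which do not affect the count.

Let us explain where the forest comes from. Let $G=\Spin(V)$ with $\dim V=m$,
and place the weights $\la,\mu$ at the points $z=\pm t$. The space
$V\otimes\CC[z]/(z^2-t^2)$ is a quadratic space of dimension $2m$ for every
$t$. For $t\neq0$, the product of two flag varieties of $G$ is a closed orbit
of $G\times G$ in the flag variety of $\Spin_{2m}$. When the two points
collide, $G\times G$ is replaced by $G[[z]]$. Now $G\lz$ is essentially the
fixed group of an involution of the loop group of $\Spin_{2m}$. Its orbits on
the affine flag variety therefore have a simple combinatorial structure, in
which the affine simple root behaves like all the others. The proof has two
parts.
\begin{enumerate}
\item The product of the characters of $\la$ and $\mu$ is a sum, with positive
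coefficients, of Euler characteristics of twisted canonical sheaves of such
orbits (Theorem \ref{collision}).
\item The contribution of each orbit can be computed by deforming the twist.
It changes only at certain walls, and each change is a sum of contributions of
smaller orbits (Theorem \ref{crossing}).
\end{enumerate}

Several ingredients have known counterparts. Comparisons between a flag variety
and a union of orbit closures in an affine flag variety go back to the
coherence conjecture of Pappas and Rapoport, proved by Zhu \cite{Zh}. The
identity in (1) is closer in form to Brion's degenerations of orbit closures
\cite{Br} and to the geometric Jacquet functor \cite{ENV}. Our moves are a
specialization of those of Lusztig and Vogan \cite{LV,Vo}, and the operators
realizing them are related to the quasi-polynomial Demazure operators of
\cite{SSV}. The initial parameter is the one that Vogan's theory \cite{Vo}
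attaches to a lowest $K$-type. For real reductive groups, deformation to
tempered parameters is the algorithm of \cite{ALTV}, and its effect on Hodge
filtrations was determined by Davis and Vilonen \cite{DV}. Part (2) is an
analogue for a loop group of the lowest Hodge piece of that theory. We prove it
directly, using only standard vanishing theorems.

The paper is organized as follows. In \S\ref{formulation} we define the forest
and state Theorems \ref{MainI} and \ref{MainII}. In \S\ref{sheaves} we attach a
sheaf to each vertex and reduce Theorem \ref{MainI} to the two statements
above. They are proved in \S\ref{PfI} and \S\ref{PfII}. Theorem \ref{MainI} has
a mild hypothesis on the weights. The appendix proves Theorem \ref{MainII},
which removes it by means of simple currents and level-rank duality.

\medskip
\noindent\textbf{Notations.} We work over $\CC$. On a flag variety,
$\cL_\zeta$ is the equivariant line bundle of weight $\zeta$, normalized to be
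nef when $\zeta$ is dominant. We say that a torus acts with weight $\zeta$ if
it acts as on the fibre of $\cL_\zeta$ at the base point. With this convention
$H^0(G/B,\cL_\la)$ has the Weyl character $\chi_\la$. A root of an affine root
system always means a Weyl conjugate of a simple root. The words ``real'' and
``imaginary'' refer only to an involution.

\section{Orbits and parameters, formulation of the rule}\label{formulation}

\subsection{Fusion coefficients}
Let $m\geq3$ and $n=\lfloor m/2\rfloor$. Let $V$ have the basis
$v_1,\dots,v_m$ and the symmetric form $q(v_i,v_j)=\delta_{i+j,m+1}$, and let
$G=\Spin(V)$. A weight of $G$ lies in $\ZZ^n$ (a tensor weight) or in
$(\frac12+\ZZ)^n$ (a spinor weight), and $\rho_G=(\frac m2-i)_{1\le i\le n}$.
Levels are measured by half the trace form of $V$. This is the usual
normalization, except that for $m=3$ our level $\ell$ is the level $2\ell$ of
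$\SL_2$. Fix $\ell\geq3$. Let $P_\ell$ be the set of dominant weights with
$\la_1+|\la_2|\leq\ell$, where $\la_2=0$ if $m=3$.

Let the affine Weyl group of $G$ act at level $\ell+m-2$. For a weight $\xi$,
define $[\xi]\in\ZZ[P_\ell]$ to be $\operatorname{sgn}(w)[\nu]$ if
$w(\xi+\rho_G)=\nu+\rho_G$ with $\nu\in P_\ell$, and to be $0$ if there is no
such $w$. Extend this linearly to characters. The Kac--Walton formula says
that
\begin{equation}\label{KW}
[\chi_\la\chi_\mu]=\sum_{\nu\in P_\ell}N_{\la\mu}^\nu\,[\nu].
\end{equation}

\subsection{Two symmetric pairs}\label{pairs}
Regard $V\lz$ as a vector space of dimension $2m$ over $\CC(\!(z^2)\!)$. Let
$q'$ be the symmetric form on it such that $zq'(a,b)$ is the odd part of
$q(a,b)$. Let $\cG$ be the Kac--Moody central extension of the loop group
$\Spin(q')$, of type $D_m^{(1)}$, and let $\cB=\cG/B$ be its flag variety. The
ordered basis $zv_1,\dots,zv_m,v_1,\dots,v_m$ determines the torus $T$, the
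Iwahori subgroup $B$ and the base point $b_+\in\cB$. For $m$ even, let $b_-$ be
obtained from $b_+$ by interchanging $v_n$ and $v_{n+1}$. For $m$ odd, put
$b_-=b_+$.

We write a weight of $T$ as $(k;y_1,\dots,y_m)$, where $k$ is the level. The
simple coroots are
\[
\al_0^\vee=k-y_1-y_2,\qquad \al_i^\vee=y_i-y_{i+1}\quad(0<i<m),\qquad
\al_m^\vee=y_{m-1}+y_m,
\]
and $\rho=(2m-2;m-1,\dots,1,0)$. Conjugation by the similitude $z$ induces an
involution $\sigma$ of $\cG$. It preserves $T$ and $B$, and it interchanges
$\al_i$ and $\al_{m-i}$. Put $K=\cG^\sigma$. We call $(\cG,K)$ the
\emph{affine pair}.

\begin{lem}\label{fixed}
(i) The group $K$ is the image of a central extension $\widehat G$ of $G\lz$.
The weight $(k;y)$ restricts to the weight of $\widehat G$ with level $k$ and
finite part $\xi=(y_i-y_{m+1-i})_{1\le i\le n}$.

(ii) Every $\sigma$-stable parahoric subgroup of $\cG$ is $K$-conjugate to one
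containing the stabilizer of $b_+$ or of $b_-$. Its intersection with $K$ is
the image of a parahoric subgroup of $\widehat G$.
\end{lem}

\begin{proof}
The Weil restriction of $G$ from $\CC\lz$ to $\CC(\!(z^2)\!)$ maps to
$\Spin(q')$ with kernel $\mu_2$. Its image is the identity component of the
fixed group of $\sigma$, and this fixed group is connected by
\cite[Theorem 8.1]{St}. The group $H^1(\CC(\!(z^2)\!),\mu_2)$ has order two, so
the image of $G\lz$ has index at most two in the group of rational fixed
points. The other coset is represented by the nontrivial element of the kernel
of $\Spin(q')\to\SO(q')$.

Let $\widehat G$ be the pullback of the central extension. It maps to $K$,
because $G\lz$ has no nontrivial characters. By the above, $K$ is generated by
its image and $T^\sigma$. As $\sigma$ permutes the simple coroots, $T^\sigma$
is a torus of dimension $n+1$, so it is the image of the maximal torus of
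$\widehat G$. The formula for $\xi$ is read off from the basis. The level is
$k$ because $\al_0^\vee+\al_m^\vee=k-\xi_1-\xi_2$ is a positive multiple of an
affine simple coroot of $\widehat G$.

By \cite[Theorem 1.9]{PY}, the fixed set of $\sigma$ in the building of $\cG$
is the building of $G\lz$. The fixed set in the closed chamber $b_+$ is given
by $\xi_1\geq\dots\geq\xi_n\geq0$ and $\xi_1+\xi_2\leq1$. Together with the
fixed set in $b_-$, it forms a closed alcove of $G\lz$. Since $G$ is simply
connected, stabilizers of points are parahoric. Applying this to the barycentre
of a $\sigma$-stable facet gives (ii).
\end{proof}

Reduction modulo $z^2$ gives the group $G'=\Spin(V\oplus zV)$ and its flag
variety $\cB_0\subset\cB$. Its weights are the vectors $y$. Let $\sigma'$ be
conjugation by the map $a+zb\mapsto b+za$. The fixed group $K'$ is the image of
$G\times G$, the two factors acting on $(1+z)V$ and $(1-z)V$. We call $(G',K')$
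the \emph{finite pair}.

Let $M\subset G'$ be the common Levi subgroup of the stabilizers $Q_+$ of $zV$
and $Q_-$ of $V$. It is a double cover of $\GL(V)$, on which $\sigma$ and
$\sigma'$ induce the same involution. Let $W^M$ be the set of shortest
representatives of the cosets $W_Mw$ in the Weyl group of $G'$, and let $w_*$
be its longest element. The varieties of Borel subgroups contained in $Q_+$ and
$Q_-$ are $\cF_+=Mb_+$ and $\cF_-=M\dot w_*b_+$.

\subsection{Parameters and moves}\label{moves}
The definitions of this subsection apply to both pairs, and to any involution
of a simply connected semisimple group. We use the notation of the affine pair,
and write $X$ for the weight lattice.

An \emph{orbit} is a $K$-orbit $x=KgB/B$ such that $g^{-1}\sigma(g)$ is
monomial. In finite type all $K$-orbits have this form \cite{RS}. The monomial
element determines the orbit. Its Weyl group element, composed with $\sigma$,
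is an involution $\theta=\theta_x$ of $X$ and of the root system. The
stabilizer of $gB$ in $K$ is the fixed group of $\sigma$ in
$gBg^{-1}\cap\sigma(gBg^{-1})$. It is an extension of $T^\theta$ by a
(pro-)unipotent group, so its character group is $X/(1-\theta)X$.

A root $\be$ is \emph{imaginary} if $\theta\be=\be$, \emph{real} if
$\theta\be=-\be$, and \emph{complex} otherwise. An imaginary root is
\emph{compact} if the involution is trivial on the corresponding $\SL_2$. A
complex simple root $\al$ is an \emph{ascent} if $\theta\al>0$ and a
\emph{descent} otherwise. The set
\[
R_x=\{\be>0\mid\theta\be<0\}
\]
is finite. Let $\rho_x$ be half the sum of the positive real roots.

Let $\al$ be a simple root with reflection $s$. The stabilizer in $K$ of the
$\al$-line through $gB$ acts on this line as follows (\cite{LV,RS}). The
description is the same in the affine case, since the stabilizer is the fixed
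group of $\sigma$ in the intersection of a minimal parahoric subgroup with its
$\sigma$-transform.
\begin{itemize}
\item If $\al$ is complex, there are two orbits, a point and its complement,
and $gB$ is the point exactly when $\al$ is an ascent. The other orbit lies in
$s\times x=Kg\dot sB/B$, whose involution is $s\theta s$.
\item If $\al$ is compact, the action is transitive.
\item If $\al$ is noncompact imaginary, the identity component acts through
$\SO_2$, and $gB$ is one of its two fixed points. The rest of the line lies in
an orbit $c^sx$, whose involution is $s\theta$.
\item If $\al$ is real, then $x=c^sy$ for one or two orbits $y$. The two fixed
points of $\SO_2$ lie in the same orbit exactly when $\al$ is nontrivial on
$T^\theta$.
\end{itemize}
These operations can be carried out on the monomial matrices
$g^{-1}\sigma(g)$; see \cite{AdC}. If $\al$ is a descent, then
\begin{equation}\label{Rx}
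R_x=\{\al,-\theta\al\}\sqcup s(R_{s\times x}).
\end{equation}
If $\al$ is noncompact imaginary, then $|R_{c^sx}|=|R_x|+1$.

\begin{dfn}
A \emph{parameter} is a triple $\ga=(x,\La,e)$, where $x$ is an orbit,
\[
\La\in X_\QQ,\qquad e\in X_\QQ^{-\theta}/(1-\theta)X,\qquad \La-e\in X .
\]
We call $\La$ the \emph{weight} and $e$ the \emph{exponent}. A root $\be$ is
\emph{integral} if $\pr{\La}{\be}\in\ZZ$. For $\zeta\in X$ we put
$\ga+\zeta=(x,\La+\zeta,e)$.
\end{dfn}

For a simple root $\al$, the number $t=\pr e\al$ is well defined modulo $1$,
and modulo $2$ if $\al$ is real. We define a formal sum $D_s\ga$ of parameters
of weight $s\La$ by the following table, in which $(x',e')$ stands for
$(x',s\La,e')$.
\begin{equation}\label{table}
\begin{array}{l|l}
\text{type of }\al&D_s\ga\\\hline
\text{ascent}&(s\times x,\,se)\\
\text{noncompact imaginary}&(c^sx,\,e)+(c^sx,\,e+\al)\\
\text{real, }0<t<1 \text{ modulo }2&(x,\,se+\al)\\
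\text{real, }t\in2\ZZ;\ \text{compact};\ \text{descent, }t\in\ZZ&-(x,\,e)\\
\text{all other cases}&0
\end{array}
\end{equation}
If the two parameters in the second row coincide, only one is taken. Put
\[
D_s^+\ga=D_s\ga+(x,s\La,e)\ \text{ if }t\in\ZZ,\qquad
D_s^+\ga=D_s\ga\ \text{ otherwise}.
\]
The added term cancels the fourth row. So $D_s^+\ga$ is always a sum of at most
three parameters, with no signs.

\begin{lem}\label{support}
Let $\be\in R_x$, and suppose that no simple root in the support of $\be$ is a
descent. Then all simple roots in its support are real.
\end{lem}

\begin{proof}
Let $J$ be the set of real simple roots. Its span is $\theta$-stable. So
$\theta$ sends every other simple root in the support of $\be$ to a positive
root outside this span. If there were such a simple root, $\theta\be$ would
have a positive coefficient.
\end{proof}

An orbit is \emph{reduced} if it has no descents. Then $R_x$ is the set of
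positive roots of $J$, so $J$ is of finite type. The image of $x$ in the flag
variety of type $J$ consists of $\sigma$-fixed points.

Let $\ga=(x,\La,e)$, with $x$ reduced, and suppose that at most one
$\be\in R_x$ is integral. We define a sum $C\ga$ of parameters of weight $\La$.
If no root of $R_x$ is integral, put $C\ga=0$. Otherwise proceed by induction
on the height of $\be$.
\begin{itemize}
\item Suppose that $\be$ is simple. If $\pr e\be$ is odd, put $C\ga=0$. If it is
even, choose the representative $e$ so that $\pr e\be=0$, and put
$C\ga=\sum_y(y,\La,e)$. The sum is over the orbits with $c^{s_\be}y=x$.
\item Suppose that $\be$ is not simple. Choose $\al\in J$ with $\pr\be\al>0$. If
$0<\pr e\al<1$ modulo $2$, put $C\ga=s\times C(D_s\ga)$, where
$s\times(y,\La',e')=(s\times y,s\La',se')$. Otherwise put $C\ga=0$.
\end{itemize}
Since $se+\al-\rho_x=s(e-\rho_x)$, the recursion shows that
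\begin{equation}\label{parity}
C\ga=0\quad\text{unless }\pr{e-\rho_x}{\be}\text{ is odd}.
\end{equation}

\subsection{Trees}\label{trees}
In this subsection we consider parameters for the affine pair whose weight has
level $\ell-2$.

The \emph{family} of $\ga$ is the affine space of parameters $(x,\La+v,e+v)$,
$v\in X_\QQ^{-\theta}$. It carries the arrangement of hyperplanes
$\pr\La\be=j$, where $\be\in R_x$ and $j\in\ZZ$. Such a hyperplane is a
\emph{wall} if it is defined by a complex $\be$, or by a real $\be$ for which
$\pr{e-\rho_x}{\be}$ is odd on it. Its \emph{outer side} is $\pr\La\be>j$ and
its \emph{inner side} is $\pr\La\be\leq j$. The sides do not depend on the
choice of $\be$, as all $\be\in R_x$ are positive on $(1-\theta)\rho$.

Suppose that $\ga$ lies on exactly one hyperplane of the arrangement. Apply
$s\times$ successively for descents $s_1,\dots,s_r$, until a parameter $\ga_r$
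on a reduced orbit is reached. Distinct positive real roots are not
proportional on $X_\QQ^{-\theta}$, so $C\ga_r$ is defined. Write
\begin{equation}\label{boundary}
D^+_{s_1}\cdots D^+_{s_r}(\ga_r+C\ga_r)=\ga+\partial\ga .
\end{equation}
The term $\ga$ arises from $\ga_r$ by using the first row of \eqref{table} at
every step. So $\partial\ga$ is a sum, with no signs, of parameters of weight
$\La$. Their orbits $y$ satisfy $|R_y|<|R_x|$.

A parameter with dominant weight is \emph{null} if there is a simple root $\al$
with $\pr\La\al=0$ that is either a descent, or real with $\pr e\al$ even. It
is \emph{terminal} if it is not null and $\theta\La=\La$. In the terminal case
$\La$ vanishes on $R_x$, so $x$ is reduced. Each connected component of $J$ is
then $\sigma$-stable. Hence either $\al_0\in J$, or
$J=\{\al_{r+1},\dots,\al_{m-r-1}\}$ with $0\leq r\leq n$. In the first case, the
\emph{label} of $\ga$ is $(\ell,0,\dots,0)$. In the second case it is the weight
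\begin{equation}\label{label}
\nu_i=\La_i-\La_{m+1-i}+1\quad(i\leq r),\qquad \nu_i=0\quad(r<i\leq n),
\end{equation}
except that the sign of $\nu_n$ is changed if $m$ is even and $x=Kb_-$. The
label lies in $P_\ell$, because $\La$ is dominant of level $\ell-2$.

\begin{dfn}\label{tree}
A \emph{tree} on $\ga$ is constructed recursively as follows.
\begin{enumerate}
\item Choose a null or terminal parameter $\ga_\infty$ in the family of $\ga$,
which is on the inner side of every wall that has $\ga$ on its inner side. If
$\ga_\infty$ is terminal, attach to $\ga$ a leaf carrying its label.
\item Choose a segment in general position whose endpoints are on the same
sides of all walls as $\ga$ and $\ga_\infty$, respectively. For each point
$\ga'$ where it crosses a wall, and each term $\delta$ of $\partial\ga'$, attach
to $\ga$ a tree on $\delta$.
\end{enumerate}
\end{dfn}

We will see in Lemma \ref{exist} that the choices can always be made if $\ga$
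has dominant weight. One follows the straight line from $\La$ towards
$\frac12(\La+\theta\La)$, slightly perturbed. A tree is finite, because $|R_x|$
decreases at each generation.

\subsection{The rule}\label{rule}
Let $\la,\mu\in P_\ell$, and assume that
\begin{equation}\label{hyp}
\la\text{ and }\mu\text{ are both tensor or both spinor weights, and }
\la_1+\mu_1<\ell .
\end{equation}
We first define a parameter $\ga_0$ for the finite pair.

For $i\leq n$, attach the numbers $\la_i+m-2i$ and $\mu_i+m-2i$ to the vectors
$(1+z)v_i$ and $(1-z)v_i$. If one of these numbers is negative, which forces
$m=2n$ and $i=n$, change its sign and use $v_{n+1}$ in place of $v_n$. Order the
$2n$ vectors so that the attached numbers are $a_1\geq\dots\geq a_{2n}$. The
first $m-1$ vectors define an isotropic flag $b\in\cB_0$. If $m$ is odd, put
$a_m=0$. If $m$ is even and the span of all $2n$ vectors is not in the same
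family of maximal isotropic subspaces as $zV$, change the sign of $a_m$.
Finally, let $p$ be the number of indices $i$ with $\la_i=\mu_i=0$, let
$d=m-2n+2p$, and replace the last $d$ entries of $a$ by zeros.

Let $J$ be the set of simple roots of $G'$ that are orthogonal to $a$, and let
$\rho_J$ be half the sum of the positive roots that they span. Let $x_0$ be the
open $K'$-orbit in $\pi_J^{-1}(K'\pi_J(b))$, where $\pi_J$ is the projection to
the flag variety of type $J$. Put
\[
\ga_0=(x_0,\La,e_0),\qquad \La=a-\rho+\rho_J,\qquad e_0=-\rho_J-\epsilon .
\]
Here $\epsilon=(0,\dots,0,\frac12)$ if $m$ is odd and $\la$ is a spinor weight,
and $\epsilon=0$ otherwise.

For each $w\in W^M$, choose a reduced word $w^{-1}w_*=s_1\cdots s_r$ and expand
\begin{equation}\label{gallery}
D^+_{s_r}\cdots D^+_{s_1}\ga_0 .
\end{equation}
Keep those terms $(x,w_*^{-1}w\La,e)$ for which $x$ meets $\cF_-$. Such an orbit
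meets $\cF_-$ in a single $G$-orbit $Gg\dot w_*b_+$, where $g\in M$ can be chosen
with $g^{-1}\sigma(g)$ monomial. To this term we associate the parameter
\begin{equation}\label{seed}
\bigl(Kg\dot wb_+,\ (\ell-2;\La),\ w^{-1}w_*e\bigr)
\end{equation}
for the affine pair. The parameters obtained in this way, counted with
multiplicity, are the \emph{seeds} of $(\la,\mu)$.

\begin{Thm}\label{MainI}
Let $m,\ell\geq3$, and let $\la,\mu\in P_\ell$ satisfy \eqref{hyp}. Then there
is a tree on each seed of $(\la,\mu)$. For any choice of these trees and any
$\nu\in P_\ell$, the fusion coefficient $N_{\la\mu}^\nu$ is the total number of
leaves with label $\nu$.
\end{Thm}

\begin{Thm}\label{MainII}
Let $m,\ell\geq3$. A fusion coefficient of $\Spin_m$ at level $\ell$ vanishes if
it involves an odd number of spinor weights. Every other one is an explicit sum
of at most eight coefficients to which Theorem \ref{MainI} applies, either for
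$\Spin_m$ at level $\ell$ or for $\Spin_\ell$ at level $m$.
\end{Thm}

The sum is written out in the appendix. Together, the two theorems give the main
result.

\begin{ex}
Let $m=4$, $\la=(i,i)$ and $\mu=(j,j)$, where $i,j$ are integers with $j>0$ and
$j+3\leq i\leq\ell/2$. Then $\La=(i-1,i-2,j+1,j)$. There is a single seed, with
orbit $x=s_4\times s_3\times Kb_+$ and exponent $0$, and
$R_x=\{\al_0,\al_1,\al_3,\al_4\}$. The values of $\al_4^\vee$ and $\al_0^\vee$ on
its weight are $2j+1$ and $\ell-2i+1$. They can be lowered together until one of
them vanishes, and then the parameter is null. This crosses
$\min(2j,\ell-2i)+1$ walls, each of which leads to one leaf. The labels are the
weights $(c,c)$ with
\[
i-j\leq c\leq\min(i+j,\ \ell-i-j).
\]
This is the fusion rule of one factor of $\Spin_4=\SL_2\times\SL_2$.
\end{ex}

\section{The sheaves attached to parameters}\label{sheaves}

In this section $P$ denotes a parahoric subgroup of $K$ in the affine case, and
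a parabolic subgroup in the finite case. It acts on a finite-dimensional stable
closed subvariety of $\cB$, and on the bundles $\cL_\zeta$ over it, through a
connected algebraic quotient. Let $\KK^P(\cB)$ be the Grothendieck group of
equivariant coherent sheaves with finite-dimensional support.

\subsection{Twisted canonical sheaves}
A \emph{datum of weight} $\La$ consists of
\begin{itemize}
\item a smooth projective irreducible $P$-variety $Y$ with an equivariant map
$f:Y\to\cB$;
\item an equivariant line bundle $\cM$ on $Y$, and an invariant $\QQ$-divisor
$\Delta$ with simple normal crossings and coefficients in $[0,1)$;
\item an equivariant isomorphism
$\cM^{c}(-c\Delta)\cong f^*\cL_{c(\La+\rho)}$, for some sufficiently divisible
$c>0$.
\end{itemize}
Its \emph{class} is $[Rf_*(\omega_Y\otimes\cM)]\in\KK^P(\cB)$.

Suppose that $\cM$ and the isomorphism are given on an open subset whose
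complement has simple normal crossings. Then $(\cM,\Delta)$ is determined on all
of $Y$. We will use the following standard facts, which do not depend on the
group action (\cite[\S3]{EV}, \cite[Chapter 9]{La}).
\begin{itemize}
\item The complex $Rf_*(\omega_Y\otimes\cM)$ depends only on the restriction of
the datum to a dense open set.
\item If $f$ is generically finite onto its image, this complex is a
torsion-free sheaf on $f(Y)$.
\item If the datum is pulled back along a generically finite Galois cover, then
$\omega_Y\otimes\cM$ is the invariant part of the direct image of the
corresponding sheaf on the cover.
\end{itemize}

Let $\ga=(x,\La,e)$ be a parameter, and let $b\in x$ be a point with
$K_b\subset P$. Choose a smooth equivariant compactification $Y$ of $Pb$ that
maps to $\cB$ and has simple normal crossing boundary. Choose a representative
$e$, and an integer $c>0$ with $ce\in(1-\theta)X$. Then $\cL_{ce}$ has an
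invariant nowhere vanishing section on $Pb$. Let $cE$ be its divisor on $Y$. We
define $\cS(\ga)$ to be the class of the datum
\[
\cM=f^*\cL_{\La+\rho-e}(\lceil E\rceil),\qquad \Delta=\lceil E\rceil-E .
\]
It does not depend on $Y$ or on the representative $e$. Clearly
$\cS(\ga+\zeta)=\cS(\ga)\otimes\cL_\zeta$. We extend $\cS$ linearly to sums of
parameters.

The map $e\mapsto\La+\rho-e$ identifies the parameters on $x$ of weight $\La$
with those characters of $K_b$ whose differential is the restriction of
$\La+\rho$. The next lemma is an isotrivial case of Koll\'ar's description of
higher direct images \cite{Ko}.

\begin{lem}\label{fibre}
Let $(Y,f,\cM,\Delta)$ be a datum of weight $\La$ such that $f(Y)$ is the closure
of $Pb$, and let $F=f^{-1}(b)$. Then each $H^i(F,\omega_F\otimes\cM)$ is a sum of
characters of $K_b$ that correspond to parameters $\delta$ of weight $\La$. The
class of the datum is
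\[
\sum_{i,\delta}(-1)^i\,[H^i(F,\omega_F\otimes\cM):\delta]\ \cS(\delta).
\]
\end{lem}

\begin{proof}
Put $S=K_b$. By homogeneity, $F$ is smooth and transversal to $\Delta$. The space
$H^i(F,\omega_F\otimes\cM)$ is a summand of the cohomology of the canonical sheaf
on an equivariant resolution of a cyclic cover of $F$. A finite cover of
$S^\circ$ acts on this variety, once $\cM$ is twisted by the character
$-\La-\rho$. A connected group acts trivially on Hodge cohomology. Hence
$S^\circ$ acts on $H^i(F,\omega_F\otimes\cM)$ by the character $\La+\rho$, and the
first assertion follows.

We may assume that some $H^i$ is nonzero, so that $\La+\rho$ is a character of
$S^\circ$. It defines a datum on $P/S^\circ$. Let $\cS'$ be the direct image in
$\cB$ of the corresponding sheaf. The variety $P\times^{S^\circ}F$ is a Galois
cover of $f^{-1}(Pb)$ with group $S/S^\circ$. As $S^\circ$ is connected and
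solvable, $P\to P/S^\circ$ has a rational section. This makes the cover
birational to $(P/S^\circ)\times F$, and the pulled back datum becomes an
external product. Its $i$th direct image is therefore
$\cS'\otimes H^i(F,\omega_F\otimes\cM)$. This identification is equivariant,
since it is so over $Pb$ and the sheaves are torsion-free. Now take invariants
under $S/S^\circ$.
\end{proof}

\subsection{The moves as operators}
Let $\al$ be a simple root. Let $p_1,p_2$ be the two projections from the variety
of pairs of points on a common $\al$-line, and let $\Sigma$ be the diagonal. For
$j\in\ZZ$ put
\[
\Pi_{s,j}(\mathcal A)=Rp_{2*}\bigl(p_1^*\mathcal A\otimes\cO((j-1)\Sigma)\bigr).
\]
The normal bundle of $\Sigma$ is $\cL_\al$, and $Rp_{1*}\cO(-\Sigma)=0$. Hence
\begin{equation}\label{string}
\Pi_{s,j+1}(\mathcal A)=\Pi_{s,j}(\mathcal A)+\mathcal A\otimes\cL_{j\al},\qquad
\chi(\cB,\Pi_{s,0}(\mathcal A))=0 .
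\end{equation}

\begin{prop}\label{rankone}
Let $\ga=(x,\La,e)$ and $h=-\pr\La\al$. Suppose that $P$ contains the stabilizer
of the $\al$-line through $b\in x$. Then
\[
\cS(D_s\ga)=\Pi_{s,\lceil h\rceil}\cS(\ga),\qquad
\cS(D_s^+\ga)=\Pi_{s,\lfloor h\rfloor+1}\cS(\ga).
\]
\end{prop}

\begin{proof}
By \eqref{string}, it is enough to prove the first formula. Let
$(Y,f,\cM,\Delta)$ be the datum of $\ga$. Let $p:Y'\to Y$ be the $\PP^1$-bundle
obtained from $p_1$ by base change, and let $f':Y'\to\cB$ be induced by $p_2$.
Comparing degrees on the fibres and restrictions to $\Sigma$, we find
\[
f'^*\cL_\zeta=p^*f^*\cL_{s\zeta}(\pr\zeta\al\Sigma),\qquad
\omega_{Y'}=p^*(\omega_Y\otimes f^*\cL_\al)(-2\Sigma).
\]
It follows that
\[
\cM'=p^*(\cM\otimes f^*\cL_{-\al})((\lceil h\rceil+1)\Sigma),\qquad
\Delta'=p^*\Delta+(\lceil h\rceil-h)\Sigma
\]
define a datum of weight $s\La$, whose class is $\Pi_{s,\lceil h\rceil}\cS(\ga)$.
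We compute this class by Lemma \ref{fibre}.

If $\al$ is an ascent or noncompact imaginary, then $F$ consists of one or two
points away from $\Sigma$. At these points $\cM'=f'^*\cL_{s\La+\rho-se}$. This
gives the first row of \eqref{table}. In the imaginary case $se=e$, and the
stabilizer permutes the points of $F$ transitively through the character $\al$.
This gives the second row.

In the other cases $F=\PP^1$, and $\deg\cM'|_F=\deg\Delta'|_F$. The divisor
$\Delta'|_F$ has coefficient $\lceil h\rceil-h$ at $\Sigma$. Apart from $\Sigma$,
it is supported on the points of the line that are not in $x$. There are no such
points if $\al$ is compact, one if it is a descent, and two if it is real.

For $\al$ compact or a descent, the degree is an integer, so it is $0$ if
$h\in\ZZ$ and $1$ otherwise. For $\al$ real, take $t=\pr e\al\in[0,2)$. An
$\SO_2$-invariant section has the same order at the two fixed points, so $E$ has
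coefficient $t/2$ at both. Also $\lceil h\rceil-h$ is the fractional part of $t$.
So the degree is $0$ for $t=0$, it is $2$ for $0<t<1$, and it is $1$ for
$1\leq t<2$.

In degree $1$, the sheaf $\omega_F\otimes\cM'$ has no cohomology. In degree $0$,
its only cohomology is $H^1$, which is the fibre of $\cM'$ at $\Sigma$. This has
weight $\La+\rho-e+h\al=s\La+\rho-e$, which gives the fourth row. In degree $2$,
its only cohomology is $H^0$, which is the fibre of $\omega_F\otimes\cM'$ at
$\Sigma$. This has weight $\La+\rho-e+\lfloor h\rfloor\al=s\La+\rho-(se+\al)$,
which gives the third row.
\end{proof}

\subsection{The invariant $\Phi$}
Consider the affine pair. Let $P$ be a parahoric subgroup, and let $A$ be a
representation of $P$ of level $\ell$. After conjugation we may assume that $P$
contains the standard Iwahori subgroup of $K$. Put
$\Ind_PA=[\operatorname{ch}A]\in\ZZ[P_\ell]$. The map $[\ \cdot\ ]$ is invariant
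under all Demazure operators of $\widehat G$. So for $P\subset P'$ we have
\begin{equation}\label{stages}
\Ind_{P'}\chi(P'/P,A)=\Ind_PA .
\end{equation}
Let $\omega_{K/P}$ be the character $2\rho_P-2\widehat\rho$ of $P$. Here $\rho_P$
is half the sum of the positive roots of the Levi factor, and
$\widehat\rho=(m-2;\rho_G)$.

Let $\ga$ be a parameter of level $\ell-2$. Then $\La+\rho$ has level
$\ell+2(m-2)$. The group $K_b$ is bounded, so it lies in some parahoric subgroup
$P$. Define
\[
\Phi(\ga)=\Ind_P\bigl(\chi(\cB,\cS(\ga))\otimes\omega_{K/P}\bigr)\in\ZZ[P_\ell].
\]

\begin{lem}
The element $\Phi(\ga)$ does not depend on $P$.
\end{lem}

\begin{proof}
Suppose that $K_b\subset P\subset P'$. If $Y$ compactifies $Pb$, then
$P'\times^PY$ compactifies $P'b$. Its canonical bundle is induced from
$\omega_{P'/P}\otimes\omega_Y$. So \eqref{stages} shows that $P$ and $P'$ give the
same result. In general, $K_b$ fixes a segment in the building that joins the
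facets of the two parahoric subgroups. The facets along this segment connect the
two subgroups by a chain of inclusions.
\end{proof}

Theorem \ref{MainI} is a consequence of the following two results and Lemma
\ref{exist}.

\begin{thm}\label{crossing}
Let $\ga$ be a parameter of level $\ell-2$. For any tree on $\ga$, the element
$\Phi(\ga)$ is the sum of $[\nu]$ over the labels $\nu$ of its leaves.
\end{thm}

\begin{thm}\label{collision}
Assume \eqref{hyp}. The seeds of $(\la,\mu)$ have dominant weight, and
$[\chi_\la\chi_\mu]$ is the sum of $\Phi(\ga)$ over all seeds $\ga$.
\end{thm}

\section{Proofs I: crossing the walls}\label{PfI}

The definition of $\cS(\ga)$ shows that, on a family, it is constant on the faces
of some locally finite arrangement of rational hyperplanes. We have to determine
where it actually changes, and by how much.

\subsection{Reduced orbits}
This subsection applies to both pairs. Let $x$ be reduced, with real simple roots
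$J$, and let $P$ be the stabilizer in $K$ of $\pi_J(b)$. Then $P$ acts on the
flag variety $\cB_J=\pi_J^{-1}\pi_J(b)$ through the identity component of the
fixed group of a split involution. It has finitely many orbits, and $Pb$ is the
open one.

The classes $\cS(\delta)$, for the parameters $\delta$ of a fixed weight on these
orbits, are linearly independent in $\KK^P(\cB_J)$. Indeed, the equivariant $K_0$
of an orbit is the free abelian group on the characters of the stabilizer, and
its $K_1$ is a direct sum of copies of $\CC^\times$. A divisible group maps
trivially to a free abelian group. So the localization sequences give a
filtration of $\KK^P(\cB_J)$ whose graded pieces are the $K_0$ of the orbits, and
the classes $\cS(\delta)$ have distinct basis elements as leading terms.

The orbits of codimension one are the orbits $y$ with $c^sy=x$ for some
$\al\in J$. As we saw in the proof of Proposition \ref{rankone}, the divisor $E$
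has coefficient $\pr e\al/2$ along such an orbit. Since $\cB_J$ is normal, it
follows that
\begin{equation}\label{effective}
E\geq0\ \text{ on }Y\qquad\text{if }\pr e\al\geq0\text{ for all }\al\in J .
\end{equation}

\begin{prop}\label{split}
Let $\ga=(x,\La,e)$ with $x$ reduced, and let $\ga'=(x,\La+v,e+v)$ with $v$
sufficiently small.
\begin{enumerate}
\item[(i)] If $\pr v\al\leq0$ for all $\al\in J$, then $\cS(\ga')=\cS(\ga)$.
\item[(ii)] Suppose that at most one root of $R_x$ is integral for $\ga$. If there
is such a root $\be$ and $\pr v\be>0$, then $\cS(\ga')=\cS(\ga)+\cS(C\ga)$.
Otherwise $\cS(\ga')=\cS(\ga)$.
\item[(iii)] If $\pr e\al=-1$ for all $\al\in J$, then $\cS(\ga)$ is the class of
the line bundle $\omega_{\cB_J}\otimes\cL_{\La+\rho-e}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ and $E'$ be the divisors of $\ga$ and $\ga'$. Then
$H=\lceil E'\rceil-\lceil E\rceil$ is a reduced divisor in the boundary of $Y$,
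and it has no component in common with $\Delta$. In case (i) we have $E'\leq E$ by
\eqref{effective}, so $H=0$.

We prove (ii). By taking residues, the class of $\omega_Y(H)$ is the sum of
$\omega_Y$ and of the canonical sheaves of all intersections of components of
$H$. The datum of $\ga$ restricts to each of these intersections. So Lemma
\ref{fibre} gives
\begin{equation}\label{jump}
\cS(\ga')-\cS(\ga)=\sum_\delta n_\delta\,\cS(\delta),\qquad n_\delta\in\ZZ,
\end{equation}
where $\delta$ runs over the parameters of weight $\La$ on the non-open orbits $y$
in $\cB_J$.

For such an orbit, $\theta_y=w\theta_x$ with $w\in W_J$ an involution. We have
$w\neq1$, since otherwise all of $J$ would be real for $y$, and $y$ would be open.
Write $w$ as a product of reflections in orthogonal roots. These roots are
imaginary for $y$, so they are integral on $\La$. Hence the sum \eqref{jump} is
empty if no root of $R_x$ is integral. Otherwise, $\theta_y=s_\be\theta_x$ for
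every $\delta$.

Suppose that $\be$ is simple. Then these orbits $y$ are the ones with
$c^{s_\be}y=x$. They are divisors, so $n_\delta$ can be computed at their generic
points, where $E$ has coefficient $\pr e\be/2$. The round-up increases exactly
when this is an integer and $\pr v\be>0$. In that case choose $e$ with
$\pr e\be=0$. By adjunction, the quotient of the two sheaves is
$\omega_y\otimes\cL_{\La+\rho-e}$ along $y$. This is the definition of $C\ga$.

Suppose that $\be$ is not simple, and let $\al\in J$ satisfy $\pr\be\al>0$. Then
$\theta_y\al=\be-\al>0$, so $\al$ is an ascent for every $\delta$. It is not
integral, so the same operator $\Pi_{s,j}$ realizes $D_s$ on $\ga$, on $\ga'$ and
on all $\delta$. Applying it to \eqref{jump}, we get
\[
\cS(D_s\ga')-\cS(D_s\ga)=\sum_\delta n_\delta\,\cS(s\times\delta).
\]
The left side vanishes unless $0<\pr e\al<1$ modulo $2$. In that case $D_s\ga$ is a
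parameter on $x$ whose integral root $s\be$ has smaller height. So (ii) follows by
induction and linear independence.

For (iii), replace $e$ by an exponent $e'$ in the family with $-1<\pr{e'}\al<0$ for
all $\al\in J$. If these numbers are close to $0$, then $\lceil E\rceil=0$ by
\eqref{effective}, and the class is the asserted line bundle. On the whole of this
region no simple root is integral, and no $\pr{e'}\al$ lies in $(0,1)$ modulo $2$.
So $C$ vanishes there, and by (ii) the class is the same at all general points of
the region. At $e$ itself, $\pr{e-\rho_x}{\be}$ is even for all $\be\in R_x$. By
\eqref{parity} and (ii), the class is the same at all general points near $e$. By
(i), it is also the class at $e$.
\end{proof}

\subsection{General orbits}
We return to the affine pair at level $\ell-2$. Let $A$ and $A'$ be integral
combinations of parameters, each having a single weight. Write $A\equiv A'$ if
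$\Phi(A+\zeta)=\Phi(A'+\zeta)$ for all $\zeta$ in the root lattice.

Let $A$ have weight $\La$, and put $h=-\pr\La\al$. The stabilizer of an $\al$-line
is bounded, so Proposition \ref{rankone} applies for a suitable $P$. Together with
\eqref{string}, it gives
\begin{equation}\label{Demazure}
\Phi(D_sA)=\sum_{0\leq j<\lceil h\rceil}\Phi(A+j\al),\qquad
\Phi(D^+_sA)=\sum_{0\leq j<\lfloor h\rfloor+1}\Phi(A+j\al).
\end{equation}
Here, for $i<0$, a sum over $0\leq j<i$ means minus the sum over $i\leq j<0$. We
also have $D_s(A+\zeta)=D_sA+s\zeta$, and likewise for $D_s^+$. Therefore, if
$A'\equiv A$ and $h'$ is the number attached to $A'$, then
\begin{equation}\label{transport}
D_sA'\equiv D_sA\ \text{ if }\lceil h'\rceil=\lceil h\rceil,\qquad
D_sA'\equiv D^+_sA\ \text{ if }\lceil h'\rceil=\lfloor h\rfloor+1 .
\end{equation}

\begin{prop}\label{walls}
Two parameters in one family that lie on the same side of every wall have the same
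$\Phi$. When a segment in general position crosses a wall at $\ga$, the value of
$\Phi$ on the outer side exceeds its value on the inner side by
$\Phi(\partial\ga)$.
\end{prop}

\begin{proof}
Let $\ga'=(x,\La+v,e+v)$ be close to $\ga$. Choose descents $s_1,\dots,s_r$ as in
\eqref{boundary}, and let $\ga_r,\ga_r'$ be the resulting parameters on a reduced
orbit. Then $\ga=D_{s_1}\cdots D_{s_r}\ga_r$, and similarly for $\ga'$. The number
$h$ that occurs when $D_{s_i}$ is applied is $\langle\La,\be_i^\vee\rangle$, where
$\be_i$ is the image under $s_1\cdots s_{i-1}$ of the simple root of $s_i$. By
\eqref{Rx}, $\be_i\in R_x$. In the same way, $s_1\cdots s_r$ carries the positive
real roots of $\ga_r$ to those of $\ga$.

Suppose that $\pr v\be\leq0$ for all $\be\in R_x$. Then $\ga_r'\equiv\ga_r$ by
Proposition \ref{split}(i), and $\ga'\equiv\ga$ by \eqref{transport}. Taking $v$
near a small negative multiple of $(1-\theta)\rho$, we see that every parameter has
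the same $\Phi$ as some nearby general parameter on the same sides of all walls.

Suppose next that $\ga$ lies on at most one hyperplane of the arrangement. If it
lies on none, or if $\ga'$ is on the inner side, then $\ga'\equiv\ga$ by
Proposition \ref{split}(ii) and \eqref{transport}. If $\ga'$ is on the outer side,
the same results give
\[
\ga'\equiv D^+_{s_1}\cdots D^+_{s_r}(\ga_r+C\ga_r)=\ga+\partial\ga .
\]
If the hyperplane is not a wall, then no $\be_i$ is integral, and $C\ga_r=0$ by
\eqref{parity}. So $\partial\ga=0$ in that case. Both assertions now follow by
joining general parameters by segments in general position.
\end{proof}

\begin{lem}\label{final}
If $\ga$ is null, then $\Phi(\ga)=0$. If $\ga$ is terminal with label $\nu$, then
$\Phi(\ga)=[\nu]$.
\end{lem}

\begin{proof}
If $\ga$ is null, there is a simple root with $h=0$ and $D_s\ga=-\ga$. The first
sum in \eqref{Demazure} is then empty.

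Let $\ga$ be terminal. Then $\pr e\al$ is odd for all $\al\in J$, and we can choose
$e$ so that all these numbers are $-1$. By Proposition \ref{split}(iii), $\cS(\ga)$
is the line bundle on $\cB_J$ of weight
\[
(\La+\rho-\rho_J)-(e+\rho_J).
\]
This weight is orthogonal to $J$, so $\chi(\cS(\ga))$ is a character of $P$. If
$\al_0\in J$, then $P$ is the maximal parahoric subgroup at the vertex
$(1,0,\dots,0)$. Its only character of level $\ell$ is $(\ell,0,\dots,0)$.

Otherwise, by Lemma \ref{fixed}, we may assume that $\cB_J$ contains $b_+$, unless
$m$ is even and $x=Kb_-$. The weight $e+\rho_J$ is orthogonal to $J$ and is negated
by $\theta$. So it is negated by $\sigma$, and it restricts to zero on $T^\sigma$.
The $i$th coordinate of the restriction of $\La+\rho-\rho_J$ is
$\La_i-\La_{m+1-i}+m+1-2i$ for $i\leq r$, and $0$ for $i>r$. The $i$th coordinate
of $\omega_{K/P}$ is $-(m-2i)$ for $i\leq r$, and $0$ for $i>r$. Their sum is
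\eqref{label}. At $b_-$, the last coordinate changes sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crossing}]
The segment in Definition \ref{tree} crosses walls only from the outer side to the
inner side. By Proposition \ref{walls},
$\Phi(\ga)=\Phi(\ga_\infty)+\sum_{\ga'}\Phi(\partial\ga')$. Now apply Lemma
\ref{final} and induction on $|R_x|$.
\end{proof}

\subsection{Existence of trees}

\begin{lem}\label{exist}
Let $\ga$ have dominant weight of level $\ell-2$. Then there is a tree on every
member of its family that is sufficiently close to $\ga$.
\end{lem}

\begin{proof}
We use induction on $|R_x|$. Move $\La$ along the segment towards
$\frac12(\La+\theta\La)$. The value of each $\be\in R_x$ is nonincreasing along it.
A simple root that is not a descent is nonnegative at both ends. So the segment can
leave the dominant cone only at a null parameter. If it stays in the cone, its
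endpoint is null or terminal. Let $\ga_\infty$ be the first null or terminal
parameter on it, and let $I=[\ga,\ga_\infty]$. Condition (1) of Definition
\ref{tree} holds for $\ga_\infty$ and every $\ga'$ close to $\ga$.

We claim that $I$ meets the walls in finitely many points. We may assume that $I$
is not a point, so that $\ga$ is not null. If $\be\in R_x$ is constant on $I$, then
$\pr\La\be=0$. By Lemma \ref{support}, $\be$ is a sum of real simple roots $\al$
with $\pr\La\al=0$. For these $\pr e\al$ is odd, so $\pr{e-\rho_x}{\be}$ is even.
Hence no wall contains $I$, which proves the claim.

Now take the segment in (2) close to $I$. It crosses walls only near these finitely
many points, whose weights are dominant and rational. The children lie in finitely
many families, on orbits with smaller $|R_y|$. The weights of each family form a
closed set. So, if the segment is close enough to $I$, each child is as close as we
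like to one of finitely many parameters with dominant weight. The induction
hypothesis applies to them.
\end{proof}

\section{Proofs II: the collision of two points}\label{PfII}

In this section we prove Theorem \ref{collision}. We keep the notation of
\S\ref{rule}, and we form the classes $\cS$ for the finite pair with $P=K'$.

\subsection{The initial parameter}
Two of the numbers attached to $\la$ differ by at least $2$, and the same holds for
$\mu$. So $J$ consists of the simple roots of the subsystem $D_d$ on the last $d$
coordinates, together with roots that correspond to ties between a number attached
to $\la$ and one attached to $\mu$. The latter roots are noncompact imaginary at
$b$. They are orthogonal to each other and to $D_d$. On the Levi factor of type
$D_d$, the fixed Lie algebra is $\mathfrak{so}_d\oplus\mathfrak{so}_d$. Hence
$\sigma'$ is split on the derived group of the Levi subgroup of type $J$, and $x_0$
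is reduced with real simple roots $J$. For $m$ odd, $\theta_{x_0}$ negates the last
coordinate. Finally $\La+\rho-e_0=a+\epsilon+2\rho_J$ is an integral weight. So
$\ga_0$ is indeed a parameter.

\begin{lem}\label{start}
(i) As a character of $G$, we have $\chi(\cB_0,\cS(\ga_0))=\chi_\la\chi_\mu$.

(ii) The weight $(\ell-2;\La)$ is dominant.
\end{lem}

\begin{proof}
Let $Z=K'\pi_J(b)$. It is a product of two flag varieties of $G$, each
parametrizing isotropic flags of length $n-p$. On each factor, the anticanonical
bundle has weight $m-2i$ in the coordinates $i\leq n-p$, and $0$ in the others. So
$\omega_Z\otimes\cL_{a+\epsilon}=\cL_\la\boxtimes\cL_\mu$. By Proposition
\ref{split}(iii), induced to $K'$, the class $\cS(\ga_0)$ is that of the pullback
of this bundle to $\pi_J^{-1}(Z)$. Now (i) follows from the Borel--Weil--Bott
theorem.

For (ii), we may assume by symmetry that $a_m\geq0$. The weight $\La$ vanishes on
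$J$, and its last $d$ coordinates are zero. Let $i<m-d$ and $\al_i\notin J$. Then
\[
\La_i-\La_{i+1}=a_i-a_{i+1}-1-\tfrac12\,\#\{\text{ties adjacent to }\al_i\}.
\]
This is nonnegative, because $a_i-a_{i+1}\geq2$ next to a tie. If $d<m$, then
$\La_{m-d}$ equals $\min(|\la_{n-p}|,|\mu_{n-p}|)$, diminished by $\frac12$ in case
of a tie. In that case the two entries are equal and nonzero. So $\La_{m-d}\geq0$,
and $\La$ is dominant for $G'$.

It remains to show that $\La_1+\La_2\leq\ell-2$. This is clear if $d=m$. Otherwise
we may suppose that $\la_1\geq\mu_1$. If $n\geq2$ and $a_2=|\la_2|+m-4$, then
$\La_1+\La_2\leq\la_1+|\la_2|-\frac52$. If not, then $a_2=\mu_1+m-2$ is not tied
with $a_3$, and $\La_1+\La_2=\la_1+\mu_1-1$. This is at most $\ell-2$ by
\eqref{hyp}.
\end{proof}

\subsection{A decomposition of the identity}
We now retain only the action of $G\subset M$. For $w\in W^M$ we define two maps
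\[
A_w:\KK^G(\cF_+)\to\KK^G(\cB_0),\qquad B_w:\KK^G(\cB_0)\to\KK^G(\cF_-).
\]
The map $A_w$ is the direct image, followed by the operators $\Pi$ that realize the
moves $D$ along a reduced word for $w$, starting from the weight $w\La$. The map
$B_w$ consists of the operators $\Pi$ that realize the moves in \eqref{gallery},
starting from the weight $\La$, followed by the derived restriction to $\cF_-$.

\begin{lem}\label{identity}
Each $B_wA_w$ is an isomorphism, and $\sum_{w\in W^M}A_w(B_wA_w)^{-1}B_w$ is the
identity of $\KK^G(\cB_0)$.
\end{lem}

\begin{proof}
The $Q_+$-orbits $Q_+\dot wb_+$, $w\in W^M$, are $G$-equivariant vector bundles
over $\cF_+$. A class $A_w(\mathcal A)$ is supported on the closure of the orbit of
$w$. On that orbit it is the pullback of $\mathcal A$, tensored with a fixed line
bundle. By localization and homotopy invariance, the images of the maps $A_w$ span
$\KK^G(\cB_0)$. So it suffices to show that $B_wA_v=0$ for $v\neq w$, and that
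$B_wA_w$ is an isomorphism.

The operators are given by kernels on $\cB_0\times\cB_0$. We compute these by
Proposition \ref{rankone} for the pair $(G'\times G',G')$, whose orbits are the
relative positions $u$, and for which all roots are complex. The structure sheaf of
the diagonal is the class of a parameter of weight $(-v\La,v\La)$. The moves along
$v$ turn it into a single parameter in position $v$. The move $D_s^+$ kills a
parameter in position $u$ if $us<u$. If $us>u$, it produces one parameter in
position $us$, and possibly one in position $u$. So the kernel that defines
$B_wA_v$ is a sum over certain sequences
\[
v=u_0,u_1,\dots,u_r,\qquad u_{j-1}s_j>u_{j-1},\qquad
u_j\in\{u_{j-1},u_{j-1}s_j\}.
\]
Every point of $\cF_+\times\cF_-$ has relative position in $W_Mw_*$, and these
positions form an open set. So only sequences with $u_r\in W_Mw_*$ contribute.

Let $\varpi$ be the fundamental weight with stabilizer $W_M$, and put
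$w_j=ws_1\cdots s_j\in W^M$. The simple coroot of $s_j$ is negative on
$w_j^{-1}\varpi$ and nonnegative on $u_{j-1}^{-1}\varpi$. So if
$u_j^{-1}\varpi=w_j^{-1}\varpi$, then $u_j\neq u_{j-1}$, and the same equality holds
for $j-1$. It holds for $j=r$. Hence $v=w$, and $u_j=w_j$ for all $j$.

This sequence does occur. It gives the kernel of the moves $D$ along $w_*$, starting
from the weight $w\La$. Over $\cF_+\times\cF_-$, this kernel is a line bundle on the
graph of the isomorphism $gb_+\mapsto g\dot w_*b_+$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{collision}}
Let $P_0\subset K$ be the parahoric subgroup that corresponds to $G[[z]]$. It is the
stabilizer of $\cB_0$, so it contains the stabilizers of all points and all
$\al$-lines in $\cB_0$. It acts on $\cB_0$ through $G\ltimes U$, where
$U=\exp(z\,\mathfrak{so}(V))$ is the unipotent radical of $Q_+$.

Consider a parameter $\delta=(Kgb_+,w\La,e_1)$ for the affine pair, with $g\in M$.
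Its class $\cS(\delta)$, formed with $P=P_0$, comes from $\cF_+$. Its involution
sends the roots of $U$ to positive roots that involve $\al_0$. So the moves $D$
along a reduced word for an element of $W^M$ are all ascents. By Proposition
\ref{rankone},
\begin{equation}\label{Aw}
A_w\cS(\delta)=\cS(Kg\dot wb_+,\La,w^{-1}e_1).
\end{equation}
By the last paragraph of the preceding proof, $B_wA_w\cS(\delta)$ is the restriction
to $\cF_-$ of $\cS(Kg\dot w_*b_+,w_*^{-1}w\La,w_*^{-1}e_1)$.

The sets $U\cF_-$ and $K'\cF_-$ are open in $\cB_0$, and both are homogeneous
bundles with fibre $\cF_-$. Indeed, $V$ is the graph of an anti-isometry from
$(1+z)V$ to $(1-z)V$, so its $K'$-orbit is open and its stabilizer acts on $\cF_-$
through $\SO(V)$. It follows that, for either pair, the restriction of a class
$\cS$ to $\cF_-$ vanishes if the orbit does not meet $\cF_-$. Otherwise it is the
class of the datum with the same weight and exponent on the corresponding
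$G$-orbit, tensored with the determinant of the conormal space of $\cF_-$. This
determinant is a character of $G$, so it is trivial.

Thus $B_w\cS(\ga_0)$ is the sum of the restrictions of those terms of
\eqref{gallery} that were kept. The restriction of a term with exponent $e$ equals
$B_wA_w\cS(\delta)$, where $e_1=w_*e$. By Lemma \ref{identity} and \eqref{Aw},
\[
\cS(\ga_0)=\sum_{\text{seeds }\ga}\cS(\ga)\qquad\text{in }\KK^G(\cB_0).
\]
Take Euler characteristics and apply $[\ \cdot\ ]$. The character $\omega_{K/P_0}$
is trivial on $G$, so the right side becomes $\sum\Phi(\ga)$. By Lemma \ref{start},
the left side becomes $[\chi_\la\chi_\mu]$, and the seeds have dominant weight. This
proves Theorem \ref{collision}. In view of \eqref{KW}, it also completes the proof
of Theorem \ref{MainI}. \qed

\section{Appendix: simple currents and level-rank duality}

We prove Theorem \ref{MainII}. Let $\la\mapsto\bar\la$ change the sign of $\la_n$ if
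$m$ is even, and let it be the identity if $m$ is odd. Let $\tau\la$ be obtained
from $\bar\la$ by replacing $\la_1$ with $\ell-\la_1$. This is the action of a simple
current, so $N_{\tau\la,\mu}^{\tau\nu}=N_{\la\mu}^\nu$. Let $\Ga$ be the group
generated by these two involutions. It has order $4$ for $m$ even and order $2$ for
$m$ odd.

By \eqref{KW}, a coefficient with an odd number of spinor weights is zero. In the
other cases we may permute the three weights, dualizing as needed, so that $\nu$ is a
tensor weight. Using $\tau$, we may assume that $\la_1,\mu_1\leq\ell/2$. Then
\eqref{hyp} holds unless $\la_1=\mu_1=\ell/2$.

Suppose that $\la_1=\mu_1=\ell/2$, that $m$ is even, and that
$(\la_n,\mu_n)\neq(0,0)$. Apply a simple current of spinor type to $\la$, and its
inverse to $\mu$. The coefficient is unchanged, and the first coordinates become
$\ell/2\pm\la_n$ and $\ell/2\pm\mu_n$. After another use of $\tau$, condition
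\eqref{hyp} holds.

There remains the case that $\la$ and $\mu$ are fixed by $\Ga$. We may then assume
that $\nu_1\leq\ell/2$ and $\nu_n\geq0$. Put $\kappa=\ell+m-2$ and
\[
I_m=(\tfrac m2+\ZZ)\cap[0,\tfrac\kappa2],\qquad
I=(\tfrac\kappa2+\ZZ)\cap[0,\tfrac\kappa2],
\]
where $0$ is removed from $I$ if $m$ is odd. Both sets have
$n+\lfloor\ell/2\rfloor$ elements. The entries of $\la+\rho_G$ form a subset of $I$.
Its complement is the set of entries of $\la'+\rho_{\Spin_\ell}$ for a weight $\la'$
of $\Spin_\ell$ of level $m$. Define $\mu'$ in the same way. The entries of
$\nu+\rho_G$ form a subset of $I_m$. We define $\nu'$ from the image of its
complement under the bijection $t\mapsto\frac\kappa2-t$ from $I_m$ to $I_\ell$.

Let $N'$ and $\Ga'$ refer to $\Spin_\ell$ at level $m$. The subsets for $\la$ and
$\mu$ contain $\kappa/2$, so $\la'_1,\mu'_1<m/2$. Hence \eqref{hyp} holds for all the
coefficients on the right side of the next formula, and Theorem \ref{MainII} follows
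from it. The formula is a case of the level-rank duality of \cite{MNRS}. We include a
proof.

\begin{prop}
If $\la$ and $\mu$ are fixed by $\Ga$, then
\[
N_{\la\mu}^\nu=\sum_{\mu''\in\{\mu',\bar\mu'\}}\ \sum_{\nu''\in\Ga'\nu'}
N'^{\,\nu''}_{\la'\mu''}.
\]
\end{prop}

\begin{proof}
Let $\varphi=\cos$ if $m$ is even and $\varphi=\sin$ if $m$ is odd. Put
$\varepsilon_t=2^{-1/2}$ for $t\in\{0,\kappa/2\}$, and $\varepsilon_t=1$ otherwise.
The numbers
\[
u_{lt}=2\kappa^{-1/2}\varepsilon_l\varepsilon_t\,\varphi(2\pi lt/\kappa)
\]
form orthogonal matrices on $I\times I_m$ and on $I_m\times I_m$, namely discrete
sine or cosine transforms. For an $n$-element subset $H\subset I_m$, let $u_{\la H}$
be the minor with rows $\la+\rho_G$ and columns $H$.

Let $\overline N$ be the average of $N_{\la\mu}^\nu$ over the action of $\Ga^3$ on the
three weights. We compute it by the Verlinde formula. By the Kac--Peterson formula
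\cite[Theorem 13.8]{Kac}, the average of the modular matrix entry $S_{\la\eta}$ over
the $\Ga$-orbit of $\la$ vanishes if $\eta$ is a spinor weight. If $\eta$ is a tensor
weight, it is a constant times $\det\varphi(2\pi l_it_j/\kappa)$, where
$l=\la+\rho_G$ and $t=\eta+\rho_G$. The $\Ga$-orbits of tensor weights correspond to
the subsets $H$, and the orbit of $H$ has $|\Ga|\prod_{t\in H}\varepsilon_t^2$
elements. It follows that
\begin{equation}\label{Ver}
\Bigl(\tfrac12\,|\Ga\la|\,|\Ga\mu|\,|\Ga\nu|\Bigr)^{1/2}\,\overline N
=\sum_H\frac{u_{\la H}\,u_{\mu H}\,u_{\nu H}}{u_{0H}} .
\end{equation}
The constant is fixed by the case $\mu=\la$, $\nu=0$. This computation does not use
the invariance of $\la$ and $\mu$ under $\Ga$, so it also applies to
$\la',\mu',\nu'$.

The substitution $t\mapsto\frac\kappa2-t$ on $I_m$ turns the two matrices for
$\Spin_m$ into those for $\Spin_\ell$, up to signs of rows and columns. By Jacobi's
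identity, complementary minors of an orthogonal matrix agree up to a sign, which is
the product of a sign depending on the rows and a sign depending on the columns. The
signs that depend on $H$ cancel in \eqref{Ver}. So the right sides of \eqref{Ver} for
the two groups agree up to sign. They are nonnegative, so they are equal.

We have $|\Ga\la|=|\Ga\mu|=1$ and $|\Ga'\la'|=|\Ga'\mu'|=|\Ga'|$. Each of the points
$0$ and $\kappa/2$ that lies in $I_m$ belongs either to the subset for $\nu$ or to its
complement, which gives $|\Ga\nu|\,|\Ga'\nu'|=4$. Hence
\[
N_{\la\mu}^\nu=\overline N=\tfrac12\,|\Ga'|\,|\Ga'\nu'|\,\overline{N'} .
\]
The coefficient $N'$ is unchanged when $\tau$ is applied to two of its weights, or the
bar to all three. So the last expression is the asserted sum.
\end{proof}

\end{document}
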